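\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[bookmarks=false]{hyperref}

\def\E{{\mathcal{E}}}
\def\F{{\mathcal{F}}}
\def\O{{\mathcal{O}}}
\def\Z{{\mathbb{Z}}}
\def\Q{{\mathbb{Q}}}
\def\R{{\mathbb{R}}}
\def\ol{\overline}
\def\cb{\cdot\beta}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\trdeg}{trdeg}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\title[Iitaka's conjecture in large characteristic]{Iitaka's $C_{n,m}$ conjecture over a base of general type in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\tolerance=9999

\begin{abstract}
We show that for every $n$ there is an $N$ with the following property. Let $f:X\to Z$ be a separable fibration from a smooth projective $n$-fold to a smooth projective variety of general type, in characteristic $p>N$. If the generic fiber $X_\eta$ is abundant, for example of general type, then
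$$\kappa(X)\ge\kappa(X_\eta)+\kappa(Z),$$
however singular the geometric generic fiber is. The main step is a form of the theorems of Miyaoka and Campana--P\u aun on the cotangent bundle, valid for all smooth projective $n$-folds when $p>N$.
\end{abstract}
\maketitle

\section{Introduction}\label{section:intro}

By a {\it fibration} we mean a morphism $f:X\to Z$ of projective varieties with $f_*\O_X=\O_Z$. It is {\it separable} if $k(X)/k(Z)$ is separable, that is, if the geometric generic fiber $X_{\ol\eta}$ is integral.

When $X$ is smooth, the generic fiber $X_\eta$ is regular, and its Kodaira dimension is $\kappa(X_\eta)=\kappa(X_{\ol\eta},\omega_{X_{\ol\eta}})$. In positive characteristic $X_{\ol\eta}$ need not be smooth, and for the fibrations of classification theory one has no a priori control of its singularities. So one would like to have Iitaka's conjecture in the following form (\cite{Zha19}, \cite[Question 1.2]{CEKZ21}).

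\begin{ques}[\textup{$C_{n,m}$}]\label{ques}
Let $f:X\to Z$ be a separable fibration of smooth projective varieties, with $\dim X=n$ and $\dim Z=m$. Is it true that
$$\kappa(X)\ge\kappa(X_\eta)+\kappa(Z)\,?$$
\end{ques}

In characteristic zero this was proved by Viehweg when $Z$ is of general type \cite{Vie83}, and by Kawamata when the fiber has a good minimal model \cite{Kaw85}. A proof of the general case appears in the recent preprint \cite{Ope26}.

In positive characteristic with $X_{\ol\eta}$ smooth, the inequality is due to Chen and Zhang in relative dimension one \cite{CZ15}, and to Ejiri and Zhang for $n=3$ and $p>5$ \cite{EZ18}. Ejiri proved it when $X_{\ol\eta}$ is smooth, $Z$ is of general type and $K_X$ is $f$-semi-ample \cite{Eji22}. For singular $X_{\ol\eta}$ there are results of Zhang on 3-folds \cite{Zha19,Zha20}. In higher dimension Patakfalvi treated bases of general type, assuming either that the Hasse--Witt matrix of $X_{\ol\eta}$ is not nilpotent \cite{Pat18}, or that $X_{\ol\eta}$ is not uniruled and has big canonical divisor \cite{Pat25}. On the other hand, Cascini, Ejiri, Koll\'ar and Zhang found fibrations of normal varieties violating the inequality in every characteristic, of dimension at most $2p-1$ for odd $p$ \cite{CEKZ21}. Their bases and geometric fibers are uniruled.

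We prove that over a base of general type, a bound on $p$ in terms of $n$ alone can replace all conditions on singularities, on the Frobenius action and on rational curves. We call $X_\eta$ {\it abundant} if $h^0(X_\eta,lK_{X_\eta}+A)=O(l^{\kappa(X_\eta)})$ for every divisor $A$. This holds if $X_\eta$ is of general type or has a good minimal model, and so always if $\dim X_\eta\le2$ \cite{Tan20}. We write $\kappa_\sigma$ for Nakayama's numerical Kodaira dimension.

\begin{thm}\label{thm:main}
For every $n$ there is an integer $N=N(n)$ such that the following holds over any algebraically closed field of characteristic $p>N$. Let $f:X\to Z$ be a separable fibration of smooth projective varieties with $\dim X=n$, $\kappa(X_\eta)\ge0$ and $\kappa(Z)\ge0$.
\begin{itemize}
\item[(1)] The divisor $NK_X-f^*K_Z$ is pseudo-effective.
\item[(2)] If $Z$ is of general type, or if $K_X$ is nef, then
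$$\kappa_\sigma(X)\ge\kappa(X_\eta)+\kappa(Z).$$
\item[(3)] If $Z$ is of general type and $X_\eta$ is abundant, then
$$\kappa(X)\ge\kappa(X_\eta)+\kappa(Z).$$
\end{itemize}
\end{thm}

By (2), Question \ref{ques} also has a positive answer over an arbitrary base when $p>N$ and $K_X$ is semi-ample. We deduce Theorem \ref{thm:main} from a statement about the tangent bundle. For a subsheaf $\F\subset T_X$ put $K_\F=-c_1(\F)$.

\begin{thm}\label{thm:CP}
For every $n$ there is an integer $N=N(n)$ such that the following holds over any algebraically closed field of characteristic $p>N$. If a smooth projective $n$-fold $X$ is not separably uniruled, then $K_X$ is pseudo-effective, and so is $K_\F+NK_X$ for every subsheaf $\F\subset T_X$.
\end{thm}

For instance, if $K_X\equiv0$ and $p>N$, then $T_X$ is semistable for every polarization, even if $X$ is unirational. In characteristic zero $K_\F$ itself is pseudo-effective, by Campana and P\u aun's strengthening \cite{CP19} of Miyaoka's theorem \cite{Miy87}. In positive characteristic, Ekedahl's examples show that the term $NK_X$ cannot be dropped (see \cite[Section 5.1]{Lan19}), and Sato's examples \cite{Sat93} show that a condition on $p$ is needed. The closest earlier results are Langer's \cite{Lan15}. They use bend and break, so the exceptions they allow include inseparably uniruled varieties.

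Our constant $N(n)$ is not explicit. We do not settle Question \ref{ques} for arbitrary bases, nor do we remove abundance from (3).

The proof of Theorem \ref{thm:CP} uses neither resolution of singularities nor the minimal model program in positive characteristic. Given counterexamples with $p\to\infty$, we measure divisors against an exposed ray of the dual of the pseudo-effective cone, and construct rational fibrations with birationally bounded fibers. Theorems from characteristic zero apply to these fibers, and a positivity theorem then gives a contradiction. Several ideas have earlier sources. Hwang and Keum obtained fibrations from small Seshadri constants in characteristic zero \cite{HK03}. Birational boundedness is used to exclude small volumes in \cite{HM06,Bir19}. Producing jets by the trace map comes from \cite{MS14}. Our positivity theorem adapts the induction of Siu and P\u aun \cite{Siu98,Pau07} to the Frobenius techniques of \cite{Sch14,Pat14,Eji22}.

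Section \ref{section:prelim} collects the tools and proves the positivity theorem. The fibration with bounded fibers is constructed in Section \ref{section:bounded}. Theorems \ref{thm:CP} and \ref{thm:main} are proved in Sections \ref{section:CP} and \ref{section:main}.

\medskip
\textbf{Notation and Conventions:} The field $k$ is algebraically closed of characteristic $p>0$, and $q=p^e$. Divisors are integral unless stated otherwise. The number $\kappa_\sigma(X)$ is the largest integer $j$ such that $\limsup_l h^0(X,lK_X+A)/l^j>0$ for some divisor $A$.

We regard $H^0(X,jK_X+D)$ as the space of rational $j$-canonical forms with poles bounded by $D$. For effective $D$ we put $V(D)=H^0(X,D)\subset k(X)$. The polar divisor of a function $\phi$ is $(\phi)_\infty$. A product of vector spaces of functions or forms is the span of the products of their elements.

All subfields of $k(X)$ contain $k$. A prime divisor $P$ is {\it horizontal} over a subfield $L$ if its valuation $v_P$ is trivial on $L$, and {\it vertical} otherwise. We say that $X$ is {\it separably uniruled} if $k(X)$ has a finite separable extension of the form $k(Y\times\mathbb P^1)$.

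\section{Preliminaries}\label{section:prelim}

\subsection{The trace map}
Let $Y$ be a normal variety over $k$. The trace $T^e$ of the $e$-th iterate of Frobenius is an additive map from rational $(1+qj)$-canonical forms to rational $(1+j)$-canonical forms. It satisfies $T^e(u^q\omega)=uT^e(\omega)$, and it sends $H^0(Y,K_Y+qD)$ into $H^0(Y,K_Y+D)$. In \'etale coordinates $t$, with $\mathbf 1=(1,\dots,1)$, we have
\begin{equation}\label{eq:trace}
T^e(t^{q(a+\mathbf 1)-\mathbf 1}dt)=t^adt,
\end{equation}
and all other monomials are sent to zero. Hence every rational canonical form has the expansion
\begin{equation}\label{eq:expand}
\omega=\sum_{0\le a_j<q}c_a^q\,t^adt,\qquad c_a\,dt=T^e(t^{(q-1)\mathbf 1-a}\omega).
\end{equation}
The same holds on a smooth variety $G$ over a finitely generated extension $L$ of $k$, where we take $\O_G(K_G)=\det\Omega_{G/k}\cong\omega_{G/L}$.

\subsection{Pseudo-effective divisors}
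\begin{thm}\label{thm:known}
Let $X$ be a smooth projective variety over an algebraically closed field.
\begin{itemize}
\item[(1)] \textup{(\cite[V.1.4]{Nak04}, \cite[Theorem A]{Mus13})} If $A$ is a sufficiently large multiple of an ample divisor, then $H^0(X,D+A)\ne0$ for every pseudo-effective divisor $D$.
\item[(2)] \textup{(\cite{BDPP13})} In characteristic zero, $X$ is uniruled unless $K_X$ is pseudo-effective.
\item[(3)] \textup{(\cite{CP19})} In characteristic zero, if $K_X$ is pseudo-effective, then so is the determinant of every torsion-free quotient of $\Omega_X$.
\end{itemize}
\end{thm}

We also use two standard facts, valid in any characteristic. If $H$ and $H'$ are nef on a projective variety of dimension $r$ and $H^r>rH^{r-1}\cdot H'$, then $H-H'$ is big \cite[Theorem 2.2.15]{Laz04}. If $H$ is ample and $|mH|$ separates jets of order exactly $s_m$ at a smooth point $w$, then $s_m/m$ tends to the Seshadri constant $\inf_{C\ni w}H\cdot C/\mult_wC$ (\cite[Theorem 5.1.17]{Laz04}, \cite[Section 2]{MS14}).

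\subsection{Models over a subfield}\label{ss:models}
Let $Y$ be a normal projective variety and $L\subset k(Y)$ a subfield. A {\it smooth model} of $Y$ over $L$ is a smooth, projective, geometrically integral $L$-variety $G$ with function field $k(Y)$.

Each horizontal prime divisor $P$ of $Y$ has a center on $G$. The center is a divisor except for finitely many $P$, which we call {\it exceptional}. Let $a(P)\ge0$ be the order along $P$ of a local generator of $\O_G(K_G)$ at the center. For a divisor $\Delta$ on $G$, let $\Delta_Y=\sum v_P(\Delta)P$, the sum being over the non-exceptional horizontal $P$.

\begin{lem}\label{lem:mult}
Let $\Delta$ be an effective divisor on $G$ with multiplicity at most $l\ge1$ at every point. Then $v_P(\Delta)\le l\,a(P)$ for every exceptional $P$. In particular, the horizontal poles on $Y$ of any $s\in H^0(G,lK_G+\Delta)$ are bounded by $\Delta_Y$.
\end{lem}
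\begin{proof}
We reach $P$ by repeatedly localizing at its center and blowing up \cite[Lemma 2.45]{KM98}. All the local rings involved are regular, and the multiplicity of the strict transform of $\Delta$ does not increase. So each blow-up has nonnegative discrepancy with respect to the strict transform of $\frac1l\Delta$.
\end{proof}

Now let $X$ be smooth and projective, and assume that $k(X)/L$ is a regular extension. A vertical prime divisor of $X$ induces a divisorial valuation of $L$, and on a given model of $L$ only finitely many of these have a center of codimension at least two. So we can choose a normal projective model $W$ of $L$ on which all of them are divisors. Outside a subset of codimension two, $g:X\dashrightarrow W$ is then a flat morphism to the smooth locus of $W$. Thus Weil divisors can be pulled back by $g$, and we put
$$K_{X/L}=K_X-g^*K_W.$$

\begin{lem}\label{lem:basechange}
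Let $\pi:Y\to X$ be the normalization of $X$ in $k(X)\otimes_LL^{1/q}$. Then $\pi^*(K_{X/L}+\frac1qg^*K_W)-K_Y$ is linearly equivalent to an effective divisor.
\end{lem}
\begin{proof}
We work over the open set where $g$ is flat and $W$ is smooth. Let $W'\to W$ be the Frobenius morphism of order $q$, under which $K_W$ pulls back to $qK_{W'}$. The scheme $X\times_WW'$ is integral and Gorenstein, and its canonical divisor is the sum of the pullbacks of $K_{X/L}$ and $K_{W'}$. Its normalization is $Y$, and the effective divisor in the statement is the conductor.
\end{proof}

\subsection{Positivity of the relative canonical divisor}
Let $G$ be a smooth model of $X$ over $L$ of dimension $d\ge1$, with an effective very ample divisor $H$. For a divisor $\Delta$ on $G$ put $\deg\Delta=\Delta\cdot H^{d-1}$. For a nonzero function $\phi$, let $\deg\phi$ be the degree of its polar divisor on $G$. The multiplicity of an effective divisor at any point is at most its degree.

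The next theorem will give the final contradiction in Section \ref{section:CP}.

\begin{thm}\label{thm:pos}
Let $\beta\in N_1(X)_\R$ be nonnegative on effective divisors. Assume that there are an effective divisor $H'$ on $G$ and a number $C>0$ such that
\begin{itemize}
\item[(a)] $H^0(G,lK_G+H')\ne0$ for all $l\ge1$;
\item[(b)] $\deg\phi\le C(D\cb+1)$ whenever $D$ is an effective divisor on $X$ and $\phi$ is a ratio of nonzero elements of $L\cdot V(D)$.
\end{itemize}
Let $\psi\in k(X)^*$, and let $\Delta$ be the sum of $H'$ and the polar divisor of $\psi$ on $G$. Then
$$\deg\psi\le C\big((\deg\Delta)K_{X/L}+\Delta_X\big)\cb.$$
\end{thm}

We first prove an extension lemma. Its point is that $A$ does not depend on $m$.

\begin{lem}\label{lem:ladder}
Let $Y$ be a normal projective variety with a smooth model $G$ over $L$. Let $w_1,\dots,w_r$ be a separating transcendence basis of $L/k$, and put $R=\sum(w_j)_\infty$ on $Y$. Let $\Delta$ be an effective divisor on $G$ with multiplicity at most $l\ge1$ at every point. Then there is an effective divisor $A$ on $Y$ such that
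$$s^m\in L\cdot H^0\big(Y,ml(K_Y+(r+1)R)+m\Delta_Y+A\big)$$
for all $s\in H^0(G,lK_G+\Delta)$ and all $m\ge0$.
\end{lem}
\begin{proof}
Let $H_1$ be $\dim G+1$ times an effective very ample divisor, and put $F_j=jK_G+\Delta+jH_1$.

Step 1: We construct $L$-subspaces $S_j\subset H^0(G,F_j)$, for $0\le j\le l$, such that the base ideal of $S_j$ has order at most $l-j$ at every point. Let $S_0=L\cdot1$. Given $S_j$, fix a basis of it, and for each basis element $u$ consider
$$T^e\big(u^{q-1}H^0(G,K_G+F_j+qH_1)\big)\subset H^0(G,F_{j+1}).$$
These spaces decrease with $e$, because $T^{e+1}(u^{pq-1}\omega)=T^e(u^{q-1}T^1(u^{p-1}\omega))$. Let $S(u)$ be their stable value, and put $S_{j+1}=\sum_uS(u)$.

For $e\gg0$ the Frobenius push-forward of $\O_G(K_G+F_j+qH_1)$ is globally generated, by Serre vanishing and Castelnuovo--Mumford regularity. By \eqref{eq:expand}, the base ideal $\mathfrak c$ of $S(u)$ then satisfies $u^{q-1}\in\mathfrak c^{[q]}$ locally. So $\ord\mathfrak c\le\frac{q-1}q\ord u$ at every point. Orders are integers, so $S_{j+1}$ has the required property.

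Step 2: Since $S_l$ has no base points, there is a $b\ge1$ with
\begin{equation}\label{eq:full}
S_l\cdot H^0(G,bH_1)=H^0(G,F_l+bH_1).
\end{equation}
Choose $c\ge1$ such that every $K_G+F_j+cH_1$ is $0$-regular with respect to $H_1$. Choose $A$ large enough to bound the horizontal poles on $Y$ of all elements of $H^0(G,(b+l)H_1)$ and of the spaces
$$H^0\big(G,K_G+c(F_j+(b+l-j)H_1)\big),\qquad0\le j<l.$$
Put $D_{m,j}=(ml+j)(K_Y+(r+1)R)+m\Delta_Y+A$. We prove by induction that
$$s^m\,S_j\cdot H^0(G,(b+l-j)H_1)\subset L\cdot H^0(Y,D_{m,j}).\leqno(*)_{m,j}$$
The lemma follows from $(*)_{m,0}$. After enlarging $A$ we may assume $(*)_{0,0}$. By \eqref{eq:full}, $(*)_{m,l}$ implies $(*)_{m+1,0}$.

Step 3: Assume $(*)_{m,j}$ with $j<l$. Let $u$ be a basis element of $S_j$, and let $v\in H^0(G,(b+l-j-1)H_1)$. For $q\ge c$ we have $s^mvS(u)\subset T^e(\Xi)$, where
\begin{align*}
\Xi&=(s^mv)^qu^{q-1}H^0(G,K_G+F_j+qH_1)=\big(s^mvu\,H^0(G,H_1)\big)^{q-c}\cdot\Xi_0,\\
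\Xi_0&=(s^mv)^cu^{c-1}H^0(G,K_G+F_j+cH_1).
\end{align*}
By Lemma \ref{lem:mult} and the choice of $A$, the horizontal poles of $\Xi_0$ are bounded by $cm\Delta_Y+A$. Vertical poles outside $R$ can be cleared by a polynomial in the $w_j$. So $\Xi_0\subset L\cdot H^0(Y,K_Y+cD_{m,j}+aR)$ for some $a$ independent of $q$.

The monomials in the $w_j$ with exponents less than $q$ span $L$ over its subfield $L^q$, and their poles are bounded by $qrR$. For $q\ge a$ we obtain
$$\Xi\subset L^q\cdot H^0\big(Y,K_Y+q(D_{m,j}+(r+1)R)\big).$$
Applying $T^e$ gives $(*)_{m,j+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pos}]
Put $l=\deg\Delta$, which we may assume to be positive. By (a) there is a nonzero $s$ such that $s$ and $s\psi$ lie in $H^0(G,lK_G+\Delta)$. Let $w_1,\dots,w_r$ be a separating transcendence basis of $L$, and put $R=\sum(w_j)_\infty$ on $X$.

Fix $q$, put $L'=L^{1/q}$, and let $\pi:Y\to X$ be as in Lemma \ref{lem:basechange}. Apply Lemma \ref{lem:ladder} to the smooth model $G_{L'}$ of $Y$, the pullback of $\Delta$, and the basis $w_j^{1/q}$. Together with Lemma \ref{lem:basechange}, it shows that $\psi^m$ is a ratio of elements of $L'\cdot H^0(Y,\pi^*D_m)$, where
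$$D_m=ml\Big(K_{X/L}+\frac{g^*K_W+(r+1)R}q\Big)+m\Delta_X+A_q$$
and $A_q$ is a divisor independent of $m$. Taking $q$-th powers, we see that $\psi^{mq}$ is a ratio of elements of $L\cdot H^0(X,qD_m)$. By (b), $mq\deg\psi\le C(qD_m\cb+1)$. Divide by $mq$, let $m\to\infty$, and then let $q\to\infty$.
\end{proof}

\section{A fibration with bounded fibers}\label{section:bounded}

In this section and the next we suppose that Theorem \ref{thm:CP} fails in dimension $n$. Then for each $i\ge2$ there are a field $k$ of characteristic $p>i$, a smooth projective $n$-fold $X$ which is not separably uniruled, and a saturated subsheaf $\F\subset T_X$ such that $K_\F+iK_X$ is not pseudo-effective. If $K_X$ is not pseudo-effective, we take $\F=T_X$.

Fix a nonprincipal ultrafilter on the set of indices $i$. All objects below depend on $i$, except for {\it constants}. Assertions are meant for almost all $i$, that is, for a set of indices in the ultrafilter. A quantity is {\it bounded} if it is at most a constant. Thus a bounded natural number is a constant, and $p$ exceeds every constant. If every sequence of objects of some kind has a given property, then for almost all $i$ all objects of that kind have it, since otherwise we could choose a sequence of counterexamples.

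\subsection{Heights}
The dual of the pseudo-effective cone has a compact base. Exposed points of this base are dense among its extreme points \cite[Theorem 18.6]{Roc70}. So the dual cone has an exposed ray $\R_{\ge0}\beta$ with
$$(K_\F+iK_X)\cb<0.$$
Let $\Theta$ be a pseudo-effective class whose zero set in the dual cone is this ray. By compactness, for every real class $D$,
\begin{equation}\label{eq:exposed}
D\cb>0\quad\Longrightarrow\quad D+t\Theta\text{ is big for }t\gg0.
\end{equation}
Put $B=-(K_X+K_\F)$. Whether or not $K_X$ is pseudo-effective, we have
\begin{equation}\label{eq:signs}
K_\F\cb<0,\qquad B\cb>0,\qquad (i-1)K_X\cb<B\cb.
\end{equation}

Let $L\subset k(X)$ be a subfield of transcendence degree $r\ge1$, and let $U\subset L$ be a finite-dimensional $k$-subspace containing $1$. Its {\it height} $h(U)$ is the least value of $D\cb$ with $U\subset V(D)$. Let $s(U)$ be the largest $s$ such that $U$ separates $s$-jets at a general point of a model of $L$. We define
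$$\lambda_L=\inf\{h(U)/s(U)\mid s(U)\ge1\}.$$

\begin{lem}\label{lem:lambda}
We have $\lambda_{k(X)}\ge B\cb/(2n+2)$. If $k(X)/L$ is regular and $g:X\dashrightarrow W$ is as in Section \ref{ss:models}, then $\lambda_L\ge-g^*K_W\cb/(r+1)$.
\end{lem}
\begin{proof}
Let $U\subset V(D)$ separate $s$-jets at a general point of $X$. We remove a subset of codimension two so that $\F$ is a subbundle, and put $\mathcal N=\ker(\Omega_X\to\F^*)$. Let $I$ be the ideal of the diagonal in $X\times X$, let $I'\subset I$ be the preimage of $\mathcal N\subset I/I^2$, and put $I_j=\sum_{a+2b\ge j}I^aI'^b$. The vector bundle
$$\mathcal P=\mathrm{pr}_{1*}\big(\mathrm{pr}_2^*\O_X(mD)\otimes\O/I_{ms+1}\big)$$
is a quotient of the bundle of $ms$-jets. So it is generically generated by $U^m$, and $c_1(\mathcal P)\cb\ge0$. It has a filtration with quotients $S^a\F^*\otimes S^b\mathcal N(mD)$ for $a+2b\le ms$. Averaging the exponents over this simplex gives
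$$\lim_{m\to\infty}\frac{c_1(\mathcal P)}{m\operatorname{rank}\mathcal P}=D+\frac s{n+1}\Big(K_\F+\frac12(K_X-K_\F)\Big)=D-\frac s{2n+2}B.$$
This proves the first assertion.

For the second, let $U\subset L$ separate $s$-jets, and let $D_W$ be the least divisor on $W$ bounding its poles. The determinant of the bundle of $s$-jets on the smooth locus shows that $D_W+\frac s{r+1}K_W$ is $\Q$-linearly equivalent to an effective $\Q$-divisor. Pull back by $g$ and use $h(U)=g^*D_W\cb$.
\end{proof}

{\it From now on we normalize $\beta$ so that $\lambda_{k(X)}=1$.} By \eqref{eq:signs},
\begin{equation}\label{eq:small}
0<B\cb\le2n+2,\qquad K_X\cb\le\frac{2n+2}{i-1}.
\end{equation}
A {\it bounded divisor} is an effective divisor $D$ on $X$ with $D\cb$ bounded. The goal of this section is the following.

\begin{prop}\label{prop:fib}
There are a constant $c$ and a subfield $L\subset k(X)$, with $k(X)/L$ regular of transcendence degree $d\ge1$, such that
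\begin{itemize}
\item[(1)] $\dim_LL\cdot V(D)\le(c\,D\cb+1)^d$ for every effective divisor $D$;
\item[(2)] $K_{X/L}\cb\le\varepsilon$ for every constant $\varepsilon>0$.
\end{itemize}
\end{prop}

\subsection{Coordinates of bounded height}
The next lemma is where the integrality of $B$ is used.

\begin{lem}\label{lem:round}
For every real class $D$ there is a divisor $M$ such that $M-D$ is big and $M\cb\le D\cb+2n+3$.
\end{lem}
\begin{proof}
Choose $j\in\Z$ with $0<(jB-D)\cb\le2n+2$. By \eqref{eq:exposed}, $jB-D+t_0\Theta$ is big for some $t_0$. By Dirichlet's theorem there are $t\ge t_0$ and divisors $M'$ with $M'-t\Theta$ arbitrarily small in $N^1(X)_\R$. Take $M=jB+M'$.
\end{proof}

\begin{lem}\label{lem:coord}
There are a bounded divisor $E$ and generators $z_0,\dots,z_n\in V(E)$ of the field $k(X)$ such that $dz=dz_1\wedge\dots\wedge dz_n\ne0$.
\end{lem}
\begin{proof}
Choose $s\ge1$ and $D_0$ such that $V(D_0)$ separates $s$-jets at a general point and $D_0\cb\le2s$. Lemma \ref{lem:round} gives $M$ with $M-\frac{n+2}sD_0$ big and $M\cb$ bounded. For $q\gg0$ the divisor $K_X+qM-\lfloor q(n+2)/s\rfloor D_0$ has a nonzero section. So $|K_X+qM|$ separates $q(n+1)$-jets at a general point. Since $\mathfrak m^{q(n+1)}\subset(\mathfrak m^2)^{[q]}$, formula \eqref{eq:trace} shows that $|K_X+M|$ separates $1$-jets there. This gives $z_1,\dots,z_n\in V(E_0)$ with $E_0$ bounded.

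Next choose $M'$ with $M'-nE_0$ big and $M'\cb$ bounded. For $q\gg0$ the ratios of the forms $\omega\in H^0(X,K_X+q(M'-nE_0))$ generate $k(X)$. Expand these forms by \eqref{eq:expand} with $t=(z_1,\dots,z_n)$. All the forms $c_adz$ lie in $H^0(X,K_X+M')$. So ratios of sections of $K_X+M'$ generate the finite separable extension $k(X)/k(z_1,\dots,z_n)$, and a general such ratio $z_0$ is a primitive element.
\end{proof}

Fix an algebraically closed field $\Omega$ of infinite transcendence degree over $k$. Below, $k'$ and $k''$ denote subfields of $\Omega$ of finite transcendence degree over $k$, and $V(D)_{k'}=V(D)\otimes_kk'$. {\it Divisors are always defined over $k$.} A point of $X(\Omega)$ is {\it generic} if it lies over the generic point of $X$. Such a point lies on no divisor.

If $\phi_1,\dots,\phi_n\in V(D)_{k'}$, then
\begin{equation}\label{eq:jac}
\frac{d\phi_1\wedge\dots\wedge d\phi_n}{dz}\in V(D')_{k'},\qquad D'=\dv(dz)+2n(E+D).
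\end{equation}
By \eqref{eq:small}, $D'$ is bounded if $D$ is.

\subsection{Zero estimates}
\begin{lem}\label{lem:curve}
Let $L\subset k(X)$ have transcendence degree $r\ge1$, and assume $\lambda_L>0$. Let $w\in W(\Omega)$ be a generic point of a projective model of $L$. Then there is a curve $C\subset W_\Omega$ through $w$ such that, for every $U\subset L$ as above, every $u\in U\otimes_k\Omega$ with $\ord_wu>rh(U)/\lambda_L$ vanishes on $C$.
\end{lem}
\begin{proof}
Otherwise finitely many such functions $u_j\in U_j\otimes\Omega$ have $w$ as an isolated common zero. After replacing $W$ by a higher normal model, each $U_j$ defines a free Cartier divisor $H_j$. For a Cartier divisor $H$ on $W$, let $h(H)$ be the intersection with $\beta$ of its transform on $X$ through the graph. This is linear in $H$, and $h(H_j)=h(U_j)$.

Add a small ample class to $H_j/\ord_wu_j$ to obtain an ample class $H_j'$ with $h(H_j')<\lambda_L/r$. Every curve $C\ni w$ satisfies $H_j'\cdot C\ge\mult_wC$ for some $j$.

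Let $H$ maximize $H^r$ on the convex hull of the $H_j'$. Then $H^{r-1}\cdot H_j'\le H^r$, so $aH-H_j'$ is big for all $a>r$ and all $j$. Since $w$ is generic, it follows that $rH\cdot C\ge\mult_wC$ for every $C\ni w$. Adding a small ample class, we may assume that $H$ is rational, still with $h(H)<\lambda_L/r$. Its Seshadri constant at $w$ is at least $1/r$. For large divisible $m$, the system $|mH|$ therefore gives a space $U$ with $h(U)/s(U)<\lambda_L$, a contradiction.
\end{proof}

Let $y\in X(\Omega)$ be generic. We call the pair $(k',y)$ {\it small} if for every constant $h$ there is a constant $b(h)$ such that
$$\dim_{k'}\{u(y)\mid u\in V(D)_{k'}\}\le b(h)\qquad\text{whenever }D\cb\le h.$$
Let $G\subset X_\Omega$ be a subvariety which is smooth at $y$. We say that $G$ has a {\it zero estimate} at $y$ if there is a constant $c$ such that
$$\ord_y(u|_G)\le c\,D\cb\qquad\text{for all $D$ and all $u\in V(D)_\Omega$ with $u|_G\ne0$}.$$
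A zero estimate implies
\begin{equation}\label{eq:hilb}
\dim_\Omega V(D)_\Omega|_G\le(c\,D\cb+1)^{\dim G}.
\end{equation}
So a field of definition of $G$ and a generic point of $G$ over that field form a small pair. The next lemma is a converse.

\begin{lem}\label{lem:zero}
Let $(k',y)$ be small. Then there is a subvariety $G\subset X_\Omega$ with a zero estimate at $y$, which is defined near $y$ by functions in $k'(X)$ whose differentials at $y$ are independent.
\end{lem}
\begin{proof}
Step 1: Let $\mathfrak p$ be the set of sequences of functions $\phi$ such that $\phi(y)=0$ and $\phi\in V(D)_{k'}$ for some bounded $D$. Choose $\phi_1,\dots,\phi_\rho\in\mathfrak p$ with independent differentials at $y$ and with $\rho$ maximal. Let $G$ be the component through $y$ of their zero set. After renumbering $z_1,\dots,z_n$,
$$t=\big(\phi_1,\dots,\phi_\rho,\ z_{\rho+1}-z_{\rho+1}(y),\dots,z_n-z_n(y)\big)$$
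is a system of local coordinates at $y$. Its entries lie in $V(D_1)_\Omega$ for a bounded $D_1$.

For $j>\rho$ consider the derivation $\delta_j=(dt/dz)\,\partial/\partial t_j$. By \eqref{eq:jac} it sends $\mathfrak p$ into spaces $V(D)_{k'}$ with $D$ bounded. By the maximality of $\rho$ it therefore preserves $\mathfrak p$. The $\delta_j$ span the tangent bundle of $G$ near $y$, and $p$ exceeds every constant. So the order at $y$ of any $\phi|_G$ with $\phi\in\mathfrak p$ exceeds every constant. Consequently, for all constants $h$ and $J$,
\begin{equation}\label{eq:rank}
\operatorname{rank}\big(V(D)_\Omega\to\O_{G,y}/\mathfrak m_y^J\big)\le b(h)\qquad\text{whenever }D\cb\le h.
\end{equation}
The bound does not depend on $J$. We may take $b(h)$ to be an integer.

Step 2: Choose a constant $h\ge(K_X+3nD_1)\cb+2n+4$, and put $J=n(b(h)+1)$. We claim that the zero estimate holds with $c=J$. If not, there is a $u\in V(D)_\Omega$ such that $\mu=\ord_y(u|_G)$ is finite and $\mu>JD\cb$. Lemma \ref{lem:round} gives $M$ such that
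$$M-3nD_1-\tfrac J\mu D\ \text{ is big},\qquad(K_X+M)\cb\le h.$$

Order the monomials in $t$ first by their degree in $t_1,\dots,t_\rho$, then by total degree, and then lexicographically. Let $\nu$ denote the least exponent of a power series or a form. Then $\nu(u)$ involves only $t_{\rho+1},\dots,t_n$, and $|\nu(u)|=\mu$.

Let $1\le j\le J$. Put $a=\lceil j\nu(u)/\mu\rceil$ and $m=\lfloor qj/\mu\rfloor$. For $q\gg0$ all entries of
$$\gamma=q(a+\mathbf 1)-\mathbf 1-m\nu(u)$$
lie between $0$ and $3q$, and there is a nonzero form
$$\omega\in H^0\big(X,K_X+qM-3qnD_1-\lfloor qJ/\mu\rfloor D\big).$$
It does not vanish at the generic point $y$. So $t^\gamma u^m\omega$ is a section of $K_X+qM$ on $X_\Omega$ with least exponent $q(a+\mathbf 1)-\mathbf 1$. By \eqref{eq:trace}, its trace is a section of $K_X+M$ with least exponent $a$. The restriction of this section to $G$ has order $|a|$ at $y$, and $j\le|a|<j+n$.

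Taking $j=n,2n,\dots,J$, we obtain $b(h)+1$ sections of $K_X+M$ whose orders on $G$ are distinct and less than $J+n$. This contradicts \eqref{eq:rank} for a member of $|K_X+M|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fib}]
Step 1: Let $d$ be the largest value of $\trdeg k'(y)/k'$ for a small pair $(k',y)$. Apply Lemma \ref{lem:curve} to the field $k(X)$. The restriction of $V(D)_\Omega$ to the resulting curve has dimension at most $(nD\cb+1)^n$. So $d\ge1$.

For any small pair $(k',y)$, the subvariety given by Lemma \ref{lem:zero} has dimension at most $d$, by \eqref{eq:hilb}. It contains the locus of $y$ over $\ol{k'}$, that is, the smallest subvariety through $y$ defined over $\ol{k'}$.

Fix a small pair $(k',x)$ attaining $d$, with $k'$ algebraically closed, and let $G$ be the locus of $x$ over $k'$. By the preceding remarks, $G$ has a zero estimate at $x$, say with constant $c$.

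Step 2: We show that $\tau G=G$ for every $\tau\in\mathrm{Aut}(\Omega/k(x))$. The variety $\tau G$ has the same zero estimate at $x$. Let $y$ be a generic point of $\tau G$ over an algebraically closed field of definition containing $k'(x)$. We claim that $(k',y)$ is small.

Let $D\cb\le h$ and $u\in V(D)_{k'}$. If all derivatives of $u$ with respect to $z_1,\dots,z_n$ of order at most $ch$ vanish at $x$, then $u$ vanishes on $\tau G$, and so $u(y)=0$. By \eqref{eq:jac}, these derivatives lie in spaces $V(D')_{k'}$ with $D'\cb$ bounded in terms of $h$. Since $(k',x)$ is small, their vanishing at $x$ is a bounded number of $k'$-linear conditions on $u$. This proves the claim.

The locus of $y$ over $k'$ thus has dimension at most $d$. It contains $\tau G$, hence $x$, hence $G$. So $\tau G=G$.

Step 3: We show that $G$ is defined over $k(x)$. Let $y$ be a generic point of $G$ over $\ol{k'(x)}$. Vanishing to order greater than $ch$ at $x$ is a bounded number of $k(x)$-linear conditions, so $(k(x),y)$ is small. The subvariety given by Lemma \ref{lem:zero} for this pair contains $G$, and so equals $G$. Thus $G$ is a generically reduced component of a scheme defined over $k(x)$, and it is defined over the separable closure of $k(x)$. By Step 2 it is defined over $k(x)$.

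Let $L$ be the residue field of the Hilbert point of $G$. Then $L\subset k'\cap k(x)$, and $x$ is a generic point of $G$ over $L$. Identify $k(x)$ with $k(X)$. Then $k(X)=L(x)$ is the function field of a geometrically integral $L$-variety whose base change to $\Omega$ is $G$. So $k(X)/L$ is regular, and (1) follows from \eqref{eq:hilb}.

Step 4: We prove (2). Put $r=n-d$, take $g:X\dashrightarrow W$ as in Section \ref{ss:models}, and put $\theta=-g^*K_W\cb$. By \eqref{eq:small} it suffices to exclude that $\theta\ge\varepsilon$ for a constant $\varepsilon>0$. Suppose that this holds. Then $r\ge1$, and $\lambda_L\ge\theta/(r+1)$ by Lemma \ref{lem:lambda}.

We may assume that $z_1,\dots,z_d$ is a separating transcendence basis of $k(X)/L$. Let $\xi_1,\dots,\xi_d$ be the dual $L$-derivations, and let $\alpha$ be a rational form on $W$ with $\dv\alpha=K_W$. The function $\xi_j\phi$ is obtained by replacing $dz_j$ by $d\phi$ in $\omega=dz_1\wedge\dots\wedge dz_d\wedge g^*\alpha$ and dividing by $\omega$. So $\xi_jV(D)\subset V(D')$, where
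$$D'=\dv\omega-g^*K_W+2dE+2D,\qquad D'\cb=(K_X+2dE+2D)\cb+\theta.$$

Fix a constant $h$ and let $D\cb\le h$. Choose an $L$-basis $v_1,\dots,v_e\in V(D)$ of $L\cdot V(D)$. By (1), $e$ is bounded. Let $U\subset L$ be the $k$-span of the coordinates of the elements of $V(D)$ in this basis. By the zero estimate, the matrix $(\xi^av_j)_{|a|\le ch,\,j\le e}$ has rank $e$. Cramer's rule expresses all coordinates through $e\times e$ determinants of such derivatives, with one common denominator. Hence $h(U)\le c'(1+\theta)$, with a constant $c'$ depending only on $h$. In particular $h(U)/\lambda_L$ is bounded, uniformly in $D$.

Let $C\subset W_\Omega$ be the curve through $w=g(x)$ given by Lemma \ref{lem:curve}. Let $k''\supset k(x)$ be an algebraically closed field of definition of $C$, and let $w'$ be a generic point of $C$ over $k''$. The values of $U\otimes k''$ at $w'$ form a $k''$-space of dimension at most $(rh(U)/\lambda_L+1)^r$. Let $y$ be a generic point, over $\ol{k''(w')}$, of the fiber of $g$ over $w'$. Since $V(D)\subset\sum_jUv_j$, the pair $(k'',y)$ is small. But $\trdeg k''(y)/k''=d+1$, a contradiction.
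\end{proof}

\section{Subsheaves of the tangent bundle}\label{section:CP}

\begin{proof}[Proof of Theorem \ref{thm:CP}]
We keep the notation of Section \ref{section:bounded}, and take $L$, $d$ and $c$ from Proposition \ref{prop:fib}. Let $\E$ be the space of $L$-derivations of $k(X)$ which lie in $\F$, and put $e=\dim_{k(X)}\E$.

\medskip
Step 1: We place the generic fiber and $\E$ in a bounded family. Choose a set of indices $I$ such that the $dz_l$ with $l\in I$ form a basis of $\F^*$ at the generic point. There $\F$ is the common kernel of forms
$$\alpha_j=dz_j-\sum_{l\in I}f_{jl}\,dz_l\qquad(1\le j\le n,\ j\notin I).$$
Each $f_{jl}$ is a ratio of sections of $K_\F+2nE$, and $K_\F\cb<0$. So the $z_j$ and the $f_{jl}$ lie in $V(E_1)$ for a bounded $E_1$. They are affine coordinates of a geometrically integral projective $L$-variety $G^\flat$ with function field $k(X)$. By Proposition \ref{prop:fib} (1), its degree is at most $d!(cE_1\cb)^d$.

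Geometrically integral subvarieties of bounded degree in a fixed projective space have finitely many Hilbert polynomials, independently of the field \cite[Corollaire 6.11]{Kle71}. So the varieties $G^\flat$ are points of one Hilbert scheme of finite type over $\Z$. They define a geometrically integral variety $G^\flat_{\mathbb K}$ over the ultraproduct $\mathbb K$ of the fields $L$, and $\mathbb K$ has characteristic zero.

\medskip
Step 2: Let $G_{\mathbb K}$ be a projective resolution of $G^\flat_{\mathbb K}$. Any finite collection of data on $G_{\mathbb K}$ spreads out over a finitely generated subring $S\subset\mathbb K$. As $S$ is finitely presented, its inclusion in $\mathbb K$ is induced by homomorphisms $S\to L$ for almost all $i$. For $S$ large enough these recover the varieties $G^\flat$. By specialization we obtain a smooth model $G$ of $X$ over $L$.

If $G_{\mathbb K}$ were uniruled, it would admit a generically \'etale rational map from some $Y_{\mathbb K}\times\mathbb P^1$. This map would specialize, and $X$ would be separably uniruled. So $K_{G_{\mathbb K}}$ is pseudo-effective, by Theorem \ref{thm:known} (2).

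The expressions $\alpha_j$ define rational $1$-forms on $G_{\mathbb K}$. Their common kernel is a saturated subsheaf of the tangent bundle. Let $\O(Q)$ be the dual of its determinant. By Theorem \ref{thm:known} (3), $Q$ is pseudo-effective. Specializing again, we obtain the following data on $G$.
\begin{itemize}
\item[(i)] A very ample divisor $H\ge0$, a bounded divisor $E_2$ on $X$ and a function $u_0\ne0$, with $u_0H^0(G,H)\subset L\cdot V(E_2)$.
\item[(ii)] A homomorphism $\Omega^e_{G/L}\to\O_G(Q)$ which is generically the restriction of forms to $\E$. Its image is $\mathcal J\otimes\O_G(Q)$, where the ideal $\mathcal J$ is trivial in codimension one and contains the ideal of an effective divisor of constant degree $c_1\ge1$.
\item[(iii)] A divisor $H'\ge0$ such that $lK_G+H'$ and $lQ+H'$ have nonzero sections for all $l\ge1$.
\end{itemize}
For (i), write a basis of sections over $\mathbb K$ as ratios of polynomials in the coordinates. Property (iii) holds over $\mathbb K$ by Theorem \ref{thm:known} (1). By upper semicontinuity it holds on every fiber of the family over $S$, for all $l$ at once.

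\medskip
Step 3: We verify condition (b) of Theorem \ref{thm:pos} with a constant $C$. Let $\phi=u/u'$ with $u,u'\in L\cdot V(D)$, and put $a=\lfloor D\cb\rfloor+1$. The linear system
$$(Lu+Lu')\cdot\big(u_0H^0(G,H)\big)^a\subset L\cdot V(D+aE_2)$$
maps $G$ birationally onto a variety of degree at least $a^{d-1}\deg\phi$. By Proposition \ref{prop:fib} (1), applied to its powers, this degree is at most $d!\,(ca(1+E_2\cb))^d$. So (b) holds for any constant $C>d!\,(c(1+E_2\cb))^d$.

By Proposition \ref{prop:fib} (2) we have $K_{X/L}\cb\le1/(2C)$. From now on we fix one index $i\ge c_1$ for which this inequality, (b), and (i)--(iii) hold. Theorem \ref{thm:pos} then gives a number $C'$ with the following property: if the horizontal poles on $X$ of $\psi\in k(X)^*$ are bounded by an effective divisor $\Psi$, then
\begin{equation}\label{eq:final}
\deg\psi\le2C\,\Psi\cb+C'.
\end{equation}

\medskip
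Step 4: Put $\Lambda=K_\F+iK_X$. We claim that there is a divisor $A_1$ such that for every $m\ge1$ the divisor $m\Lambda+A_1$ has a nonzero rational section without horizontal poles.

Choose $w_1,\dots,w_b\in L$ whose differentials form a basis of $(\F/\E)^*$ at the generic point. The wedge product with $dw_1\wedge\dots\wedge dw_b$ identifies rational sections of $Q$ with rational sections of $K_\F$. Let $P$ be a horizontal prime divisor of $X$. The $w_j$, and all functions regular at the center of $P$ on $G$, are regular along $P$. So at that center, sections of $\mathcal J\otimes\O_G(Q)$ give sections of $K_\F$ which are regular along $P$.

A local generator of $\O_G(Q)$ therefore has order at least $-v_P(\mathcal J)$ along $P$. By (ii) and Lemma \ref{lem:mult}, $v_P(\mathcal J)\le c_1a(P)$. By (iii), $mQ+miK_G+2H'$ has a nonzero section. As a rational section of $m\Lambda$, its order along $P$ is at least
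$$m(i-c_1)a(P)-2v_P(H')\ge-2v_P(H').$$
This proves the claim, with $A_1=2\sum_Pv_P(H')P$.

\medskip
Step 5: Let $A$ be very ample on $X$. Since $d\ge1$, some ratio $\phi$ of two sections of $A$ is not in $L$, and then $\deg\phi\ge1$. Since $\Lambda\cb<0$, there is a rational $a>0$ with $(\Lambda+2aA)\cb<0$.

Let $\delta>0$. By \eqref{eq:exposed}, $t\Theta-\Lambda-2aA$ is big for some $t>0$. Approximating $t\Theta$ by a big rational class, we find an effective $\Q$-divisor $\Gamma$ such that
$$\Gamma-\Lambda-2aA\ \text{ is big},\qquad\Gamma\cb<\delta.$$
For large divisible $m$, both $m(\Gamma-\Lambda-2aA)$ and $maA-A_1$ have nonzero sections. By Step 4, $m\Gamma-maA$ then has a nonzero rational section without horizontal poles. So there are two functions with horizontal poles bounded by $m\Gamma$ whose ratio is $\phi^{ma}$. One of them has degree at least $ma/2$, and \eqref{eq:final} gives
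$$ma/2\le2Cm\delta+C'.$$
This is absurd for $\delta<a/(4C)$ and $m\gg0$.
\end{proof}

\section{Subadditivity}\label{section:main}

Let $N-1$ be the integer of Theorem \ref{thm:CP}. Let $f:X\to Z$ be as in Theorem \ref{thm:main}, and put $\kappa=\kappa(X_\eta)$. Fix an effective divisor $A$ on $X$ as in Theorem \ref{thm:known} (1).

\begin{proof}[Proof of Theorem \ref{thm:main} (1)]
There are effective divisors $D_Z\sim lK_Z$ and $D_X\sim lK_X+f^*A_Z$ for some $l>0$ and some divisor $A_Z$. Suppose that $X$ is separably uniruled. Then free rational curves cover an open subset of $X$ \cite[IV.1.9]{Kol96}. Choose a free curve $\gamma:\mathbb P^1\to X$ through a point outside $D_X\cup f^{-1}(D_Z)$ at which $f$ is smooth.

Since $K_X\cdot\gamma<0\le D_X\cdot\gamma$, the map $f\gamma$ is not constant. The bundle $(f\gamma)^*T_Z$ is nef, because $\gamma^*T_X$ maps to it generically surjectively. It contains a line bundle of positive degree, coming from the tangent bundle of the normalized image curve. So $K_Z\cdot f_*\gamma<0$, which contradicts $D_Z\cdot f_*\gamma\ge0$.

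Hence Theorem \ref{thm:CP} applies to $X$. For $\F=\ker(T_X\to f^*T_Z)$, separability gives $K_\F\sim K_X-f^*K_Z-R$ with $R\ge0$. So $NK_X-f^*K_Z$ is pseudo-effective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (2)]
We use the following observation. If $H^0(X,D)$ spans a $k(Z)$-space of dimension $j$, then $h^0(X,D+lf^*K_Z)\ge j\,h^0(Z,lK_Z)$.

Suppose that $Z$ is of general type. Choose $l_0$ such that $|l_0K_{X_\eta}|$ has an image of dimension $\kappa$. For some integer $b>0$, the sections of $l_0(K_X+(b-1)f^*K_Z)$ span $H^0(X_\eta,l_0K_{X_\eta})$. By the observation,
\begin{equation}\label{eq:D1}
\kappa(X,D_1)\ge\kappa+\dim Z,\qquad\text{where }D_1=K_X+bf^*K_Z.
\end{equation}
By (1), $(bN+1)K_X-D_1$ is pseudo-effective. So $h^0(X,l(bN+1)K_X+A)\ge h^0(X,lD_1)$ for all $l$, and the assertion follows.

Suppose that $K_X$ is nef, and let $F$ be a general closed fiber. By Fujita's vanishing theorem there is a very ample $A'$ such that $H^0(X,lK_X+A')\to H^0(F,lK_X+A')$ is surjective for all $l\ge0$. Since $f$ is flat along $F$, these sections span a $k(Z)$-space of dimension at least $h^0(X_\eta,lK_{X_\eta})$. By the observation and (1),
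$$h^0\big(X,l(N+1)K_X+A+A'\big)\ge h^0(X_\eta,lK_{X_\eta})\,h^0(Z,lK_Z),$$
which gives the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (3)]
Choose $N'\ge N$ with $|N'K_{X_\eta}|\ne\emptyset$. The divisor $D=N'K_X-f^*K_Z$ is pseudo-effective. Fix a nonzero rational section $s$ of $D$ which is regular on $X_\eta$. Let $L\subset k(X)$ be the field of ratios of sections of the divisors $lD|_{X_\eta}$. It contains $k(Z)$ and has transcendence degree $\kappa+\dim Z$ over $k$. It is algebraically closed in $k(X)$, because $X_\eta$ is normal.

\medskip
Step 1: The spaces $E_l=s^{-l}H^0(X_\eta,lD+A)\subset k(X)$ increase with $l$, and
$$h^0(X_\eta,(l+l')D+A)\ge\dim_L(L\cdot E_l)\cdot h^0(X_\eta,l'D).$$
Let $l'\to\infty$. Since $X_\eta$ is abundant, $\dim_L(L\cdot E_l)$ is bounded independently of $l$. Fix an $L$-basis $e_1,\dots,e_t$ of $\bigcup_lL\cdot E_l$. For each $l$, choose a nonzero section
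$$s^l\sum_jc_{lj}e_j\in H^0(X,lD+A),\qquad c_{lj}\in L.$$

\medskip
Step 2: We claim that there is an effective divisor $R$, vertical over $L$ and independent of $l$, such that $c_{lj}s^l\in H^0(X,lD+R)$ for all $l$ and $j$.

By generic freeness \cite[Lemma 8.1]{HR74}, there is a morphism $X^\circ\to W^\circ$ from an affine open subset of $X$ to an affine model of $L$, such that the $e_j$ are regular on $X^\circ$ and $\O(X^\circ)/\sum\O(W^\circ)e_j$ is free over $\O(W^\circ)$. We may also arrange that $X^\circ$ avoids $A$ and $\dv s$. Then every $c_{lj}$ lies in $\O(W^\circ)$. So only the finitely many prime divisors $P\subset X\setminus X^\circ$ need to be considered. If $P$ is horizontal over $L$, then $s$ and $c_{lj}$ are regular along $P$.

Let $P$ be vertical, and let $\widehat L\subset\widehat{k(X)}$ be the completions at $v_P$. The extension $\widehat L/L$ is separable by excellence, so $k(X)\otimes_L\widehat L$ is a domain. Both valuations are divisorial, so there is a transcendence basis of $k(X)/L$ consisting of units whose residues are algebraically independent over the residue field of $L$. This basis remains algebraically independent over $\widehat L$. Hence $k(X)\otimes_L\widehat L\to\widehat{k(X)}$ is injective, and the $e_j$ are linearly independent over $\widehat L$. All norms on a finite-dimensional $\widehat L$-space are equivalent. So there is a number $C_P$ with
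$$\min_jv_P(c_j)\ge v_P\Big(\sum_jc_je_j\Big)-C_P\qquad\text{for all }c_1,\dots,c_t\in L.$$
The claim follows.

\medskip
Step 3: By \eqref{eq:D1}, $L$ is algebraic over the field of ratios of sections of multiples of $D_1$. So each component of $R$ is a pole of such a ratio, and $aD_1-R$ has a nonzero section for some $a>0$. By Step 2, $lD+aD_1$ has a nonzero section for every $l\ge1$. Therefore
$$\kappa\big(X,lD+(a+1)D_1\big)\ge\kappa+\dim Z.$$
For $l=(a+1)b$, this divisor is a positive multiple of $K_X$.
\end{proof}

\end{document}
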